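\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Glauber dynamics without quenched disorder]{Glauber dynamics without quenched disorder: the sine model, frustrated hypercubes and Hopfield networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Ising spins under heat-bath dynamics with a deterministic coupling matrix. We assume that the matrix has bounded operator norm and that each of its powers is entrywise close to a multiple of the identity. At any positive temperature and over any finite time horizon, the empirical measure of the trajectories converges to the law of an explicit one-spin process, which depends on the matrix only through its limiting spectrum. Hence the sine model and the fully frustrated hypercube have the same limiting dynamics as the random orthogonal model, as predicted by Marinari, Parisi and Ritort in 1994--95. Their free energies also agree at high temperature. The same theorem gives the retrieval dynamics of the asynchronous Hopfield network with an extensive number of patterns. The main tool is a dimension-free concentration and stability inequality, proved by a Girsanov argument.
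\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
Let $J$ be a symmetric $N\times N$ matrix with zero diagonal. The Glauber dynamics $\sigma(t)\in\{-1,1\}^N$, $t\in[0,T]$, at inverse temperature $\beta$ is defined as follows. The configuration $\sigma(0)$ is uniform, and each site carries a Poisson clock of rate one. When clock $i$ rings at time $t$, the spin $\sigma_i$ is redrawn according to
\begin{equation}\label{eq:update}
\PP\big(\sigma_i(t)=\pm1\,\big|\,\text{past}\big)=\tfrac12\big(1\pm\tanh(\beta h_i)\big),\qquad h=J\sigma(t-).
\end{equation}
The numbers $\beta$ and $T$ are arbitrary and fixed, and $N\to\infty$.

We are mainly interested in matrices that contain no randomness. The \emph{sine model} is
\begin{equation}\label{eq:sine}
J_{ij}=\frac{2}{\sqrt{2N+1}}\,\sin\Big(\frac{2\pi ij}{2N+1}\Big),\qquad 1\le i\ne j\le N.
\end{equation}
The \emph{fully frustrated hypercube} \cite{DPTV} has $N=2^D$ sites, the vertices of $\{0,1\}^D$. Each edge carries a coupling $\pm D^{-1/2}$, and the product of the signs around every square is $-1$. Their disordered counterpart is the \emph{random orthogonal model}, given by the off-diagonal part of $O\Lambda O^\top$. Here $O$ is Haar distributed on the orthogonal group and $\Lambda$ is a diagonal matrix of signs, asymptotically half of them positive. We ask whether the three systems have the same macroscopic evolution.

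\subsection{Motivation}
Real glasses have no quenched disorder, whereas most solvable models of glasses do. Marinari, Parisi and Ritort \cite{MPR1,MPR2} and Bouchaud and M\'ezard \cite{BM} proposed that a deterministic frustrated system generates its own disorder, and can therefore be replaced by a random one. For the sine model \cite{MPR1} and the hypercube \cite{MPR2}, the proposed replacement is the random orthogonal model. The evidence came from Monte Carlo simulations and from high temperature expansions, see also Parisi and Potters \cite{PP}.

For random couplings, physicists describe the dynamics by one effective spin with memory and coloured noise. Such equations were derived heuristically by Sommers \cite{Som} for the Sherrington--Kirkpatrick (SK) model, by Rieger {\it et al.} \cite{RSZ} for the network of Hopfield \cite{Hop}, and recently by Kabashima \cite{Kab} for rotationally invariant couplings. The rigorous theory relies on the randomness of $J$. Ben Arous and Guionnet \cite{BAG} treat soft spins and Grunwald \cite{Gru} treats Glauber dynamics, both with Gaussian couplings. Dembo {\it et al.} \cite{DLZ} and Arnese and Hu \cite{AH} allow other independent entries in asymmetric Langevin models. Fan {\it et al.} \cite{FMWW} obtain a dynamical mean-field limit for Haar distributed eigenvectors.

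Deterministic matrices have been reached for algorithms that multiply by $J$ a bounded number of times. The closest results are those of Dudeja, Lu and Sen \cite{DLS,DSL} and Wang {\it et al.} \cite{WZF}, and those of Gorini {\it et al.} \cite{GJKP}, who prove parts of the conjectures of \cite{MPR1} for such algorithms. Glauber dynamics is not of this type, since it makes about $NT$ successive updates. One can freeze the fields over short periods, as Dandi {\it et al.} \cite{DGPZ} do for the systematic scan of the SK model. They state the validity of this approximation as a conjecture, and announce further work on it.

The difficulty is a lack of stability. If two configurations differ on a fraction $d$ of the sites, their fields typically differ by $\sqrt d$. Running both with the same noise only gives $\dot d\lesssim\sqrt d$, which does not keep $d$ small. We know of no earlier limit theorem for the single-spin dynamics of the sine model, of the frustrated hypercube, or of the Hopfield network at extensive load.

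\subsection{Results and organisation of the paper}
Section \ref{sec:model} states our assumption on $J$ and constructs the effective spin. Section \ref{sec:results} contains the mean-field limit (Theorem \ref{thm:main}), its application to the three models above (Corollary \ref{cor:MPR}), and a result on free energies (Theorem \ref{thm:free}).

Section \ref{sec:tool} removes the stability obstruction, for every matrix of bounded norm (Theorem \ref{thm:conc}). The idea comes from Della Maestra and Hoffmann \cite{DMH}, who build on Lacker \cite{Lac}. They compare a McKean--Vlasov particle system with independent particles. The two drifts differ by a vector whose Euclidean norm is of order one, so the Girsanov density has moments bounded in $N$ on short time intervals. Iterating over these intervals yields a Bernstein inequality.

In our setting there is no such independent system, because each local field fluctuates at order one. However, reversing a \emph{single} spin changes the field vector by twice a column of $J$, which has Euclidean norm of order one. We therefore make $N$ changes of measure, one for each spin. We show that the $N$ densities are bounded in $L^2$ and almost orthogonal. Bessel's inequality, iterated in time, then controls the influence of all the spins together.

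Section \ref{sec:proofs} proves the mean-field results by comparison with a frozen-field dynamics. The Appendix (Section \ref{sec:app}) contains a Wiener chaos lemma and checks our assumption on the examples.

\section{Model assumptions and construction of the limit}\label{sec:model}

\subsection{The spin system}
\subsubsection*{Notation}
We write $|\cdot|$ for the Euclidean norm of a vector or tensor, so that $|B|$ is the Hilbert--Schmidt norm of a matrix $B$. The operator norm is $\|B\|$, and $|B|_\infty=\max_{i,j}|B_{ij}|$. Let $\mathcal D$ be the set of right-continuous paths $[0,T]\to\{-1,1\}$ with finitely many jumps. Limits in $N$ may be taken along a subsequence. The symbol $\lesssim$ hides a constant that depends only on $T$ and on the parameters $L,\nu,a,b,\beta_*$ introduced below.

\subsubsection*{Dynamics}
We slightly enlarge the model, to include cooling schedules and the retrieval of a pattern. Let $\beta:[0,T]\to[0,\beta_*]$ be measurable, $a,b\in\R$ and $m_0\in[-1,1]$. Let $\xi_i$ be uniform signs and $\varepsilon_i$ signs of mean $m_0$, all independent. We start from $\sigma_i(0)=\xi_i\varepsilon_i$ and use the rule \eqref{eq:update} with $\beta=\beta(t)$ and the field
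\begin{equation}\label{eq:field}
h_i(\sigma)=(J\sigma)_i+\xi_i\Big(\frac aN\sum_{j\ne i}\xi_j\sigma_j+b\Big).
\end{equation}
The model of the introduction is the case $a=b=0$.

\begin{assumption}\label{ass}
The matrices $J=J^N$ are deterministic and symmetric, with zero diagonal and $\|J\|\le L$. There is a probability measure $\nu$ on $[-L,L]$ such that, for every $p\ge1$,
$$\Big|J^p-\Big(\int x^p\,\nu(dx)\Big)\mathrm{Id}\Big|_\infty\longrightarrow0.$$
\end{assumption}

No rate of convergence is required. The measure $\nu$ is centred. Its free cumulants $\kappa_p$ are the coefficients of the function $\mathcal R(z)=\sum_{p\ge1}\kappa_{p+1}z^p$, which is analytic near $0$ and is characterised by
\begin{equation}\label{eq:Rtransform}
\int\frac{\nu(dx)}{1-z(x-\mathcal R(z))}=1.
\end{equation}
In particular, $|\kappa_p|$ grows at most geometrically.

\begin{prop}\label{prop:examples}
Once their diagonal is set to zero, the following matrices satisfy Assumption \ref{ass} for some $L$.
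\begin{itemize}
\item[(i)] Symmetric orthogonal matrices with $|J|_\infty\to0$, with $\nu=\frac12(\delta_{-1}+\delta_1)$. This covers the sine model, the fully frustrated hypercube and normalised symmetric Hadamard matrices.
\item[(ii)] Almost surely, $O\Lambda O^\top$, where $O$ is Haar distributed and $\Lambda$ is a bounded deterministic diagonal matrix whose spectral distribution tends to a centred law $\nu$.
\item[(iii)] Almost surely, $N^{-1}\sum_{\mu=2}^{P}\xi^\mu(\xi^\mu)^\top$, where the $\xi^\mu$ are independent and uniform in $\{-1,1\}^N$ and $P/N\to\alpha\in(0,\infty)$. Here $\kappa_p=\alpha$ for all $p\ge2$.
\end{itemize}
\end{prop}

The proof is in Appendix \ref{app:examples}.

\subsection{The effective spin}
Consider bounded Borel functions $m(t)$, $C(t,u)$ and $R(t,u)$, with $R(t,u)=0$ for $u>t$. We view $R$ as the operator $(Rf)(t)=\int_0^tR(t,u)f(u)du$. Products of kernels are compositions, $R^0$ is the identity, and $R^\top(t,u)=R(u,t)$. Define
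\begin{equation}\label{eq:kernels}
K=\sum_{p\ge1}\kappa_{p+1}R^p,\qquad\Gamma=\sum_{p,q\ge0}\kappa_{p+q+2}\,R^p\,C\,(R^\top)^q.
\end{equation}
Both series converge uniformly, since $|R^p(t,u)|\le(\sup|R|)^pT^{p-1}/(p-1)!$.

Suppose that $\Gamma$ is positive semidefinite. Take a centred Gaussian process $g$ with covariance $\Gamma$, a Poisson clock $\tau_1<\tau_2<\cdots$ of rate one, and a sign $s(0)$ of mean $m_0$, all independent. The \emph{effective spin} $s\in\mathcal D$ is redrawn at each $\tau_k$ by the rule \eqref{eq:update}, in the field
\begin{equation}\label{eq:efffield}
\mathsf h(t)=g(t)+\int_0^tK(t,u)s(u)\,du+a\,m(t)+b.
\end{equation}
For bounded Borel $f$, put
$$Y_t(f)=\sum_{\tau_k\le t}f(\tau_k)\,\beta(\tau_k)\big(s(\tau_k)-\tanh(\beta(\tau_k)\mathsf h(\tau_k))\big).$$

\begin{defi}\label{def:sol}
The triple $(m,C,R)$ solves the effective equation if $\Gamma$ is positive semidefinite and, for all $t,u$ and $f$,
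\begin{equation}\label{eq:DMFT}
m(t)=\E[s(t)],\qquad C(t,u)=\E[s(t)s(u)],\qquad(Rf)(t)=\E[s(t)Y_t(f)].
\end{equation}
\end{defi}

The last condition says that $(Rf)(t)$ is the linear response of $\E[s(t)]$ to an additional field $f$. We identify kernels $R$ whose rows $R(t,\cdot)$ agree almost everywhere.

\begin{prop}\label{prop:wp}
The effective equation has exactly one solution.
\end{prop}

\section{Mean-field limit and universality}\label{sec:results}

\subsection{Convergence of the dynamics}
Let $(m,C,R)$ be the solution of Proposition \ref{prop:wp}, with effective spin $s$. Let $\xi_0$ be a uniform sign independent of $s$. Write $e_N(\sigma)=\frac1{2N}\langle\sigma,J\sigma\rangle$.

\begin{thm}\label{thm:main}
Let Assumption \ref{ass} hold. For every bounded measurable function $\varphi$ on $\{-1,1\}\times\mathcal D$,
$$\frac1N\sum_{i=1}^N\varphi(\xi_i,\sigma_i)\longrightarrow\E\big[\varphi(\xi_0,\xi_0s)\big]\quad\text{in }L^1.$$
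In particular $N^{-1}\langle\xi,\sigma(t)\rangle\to m(t)$ and $N^{-1}\langle\sigma(t),\sigma(u)\rangle\to C(t,u)$. Moreover, for every $t\in[0,T]$,
$$e_N(\sigma(t))\longrightarrow e(t)=\frac12\int_0^t\big(R(t,u)\Gamma(u,t)+K(t,u)C(u,t)\big)du\quad\text{in }L^1.$$
\end{thm}

Together with Proposition \ref{prop:examples}, this answers the question of the introduction.

\begin{cor}\label{cor:MPR}
Fix $T$ and a bounded schedule $\beta(\cdot)$. The sine model, the fully frustrated hypercube and almost every realisation of the random orthogonal model have the same limiting law of spin trajectories, the same two-time correlation and the same energy curve. These are given by the effective equation with $a=b=0$ and $\mathcal R(z)=(\sqrt{1+4z^2}-1)/(2z)$.
\end{cor}

We add four comments. {\bf 1)} For the Hopfield network with $P\sim\alpha N$ patterns, started at overlap $m_0$ with the first one, take $\xi=\xi^1$, $a=1$, $b=0$ and $J$ as in Proposition \ref{prop:examples} (iii). The overlap converges to $m(t)$, and
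$$K=\alpha R(1-R)^{-1},\qquad\Gamma=\alpha(1-R)^{-1}C(1-R^\top)^{-1}.$$
This holds for every load $\alpha$ and every positive temperature.
{\bf 2)} For the semicircle law one finds $K=R$ and $\Gamma=C$, the familiar SK form. The dependence on free cumulants in \eqref{eq:kernels} is known for synchronous iterations, see Opper {\it et al.} \cite{OCW} and Fan \cite{Fan}.
{\bf 3)} The results of \cite{DLS,DSL} need entries of size $N^{-1/2+\epsilon}$. The couplings of the hypercube have size $(\log_2N)^{-1/2}$, so they are outside that class even for boundedly many iterations.
{\bf 4)} We give no rate in $N$. We do not treat zero temperature, the Metropolis rule, or horizons that grow with $N$.

\subsection{Free energy}
\begin{thm}\label{thm:free}
Let Assumption \ref{ass} hold, and let $\beta\ge0$ be a constant such that $\beta\limsup_N(\lambda_{\max}(J)-\lambda_{\min}(J))<1$. Then $N^{-1}\log\sum_\sigma\exp(\beta Ne_N(\sigma))$ converges to a limit that depends only on $\nu$ and $\beta$. In particular, the three models of Corollary \ref{cor:MPR} have the same limiting free energy for $\beta<1/2$.
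\end{thm}

For small $\beta$, the value for the random orthogonal model was computed by Bhattacharya and Sen \cite{BS}. A dynamical approach to the free energy of orthogonally invariant models appears in \cite{FMWW}. The equilibrium predictions of \cite{MPR1,MPR2} at lower temperatures are not addressed here.

\section{Probabilistic tools: a concentration inequality}\label{sec:tool}

\subsection{A Bernstein inequality and a stability estimate}
Assumption \ref{ass} is not used in this section. Let $\sigma$ be the Glauber dynamics with a deterministic initial configuration and field
$$h(\sigma)=A\sigma+\theta,$$
where $\theta\in\R^N$ and $A$ is any real matrix with zero diagonal and $\|A\|\le L'$. A \emph{driven process} $\bar\sigma$ has the same initial configuration and follows the rule \eqref{eq:update}, but in an arbitrary predictable field $\bar h(t)\in\R^N$. We consider measurable functionals $F:\mathcal D^N\to\R$ such that, for some $\ell\in\R_+^N$,
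\begin{equation}\label{eq:lip}
|F(x)-F(x')|\le\sum_{i=1}^N\ell_i\,\mathbf 1_{\{x_i\ne x_i'\}}.
\end{equation}

\begin{thm}\label{thm:conc}
There is a constant $\mathfrak c$, depending only on $(L',\beta_*,T)$, such that every $F$ satisfying \eqref{eq:lip} obeys
\begin{equation}\label{eq:bernstein}
\PP\big(|F(\sigma)-\E F(\sigma)|\ge r\big)\le2\exp\Big(-\frac{r^2}{\mathfrak c\,(|\ell|^2+|\ell|r)}\Big),\qquad r>0,
\end{equation}
and, for every driven process,
\begin{equation}\label{eq:stab}
\big|\E F(\bar\sigma)-\E F(\sigma)\big|\le\mathfrak c\,|\ell|\int_0^T\E\big|\bar h(t)-h(\bar\sigma(t))\big|\,dt.
\end{equation}
\end{thm}

Two comments are useful. {\bf 1)} For an empirical average, $|\ell|$ is of order $N^{-1/2}$. Given the initial configuration, the fluctuations are thus of order $N^{-1/2}$ at every temperature. Likewise, an error of root mean square $\eta$ in the fields moves the average by $O(\eta)$. {\bf 2)} Absorbing a change of initial condition into a change of measure is also the principle behind Harnack inequalities, see Arnaudon {\it et al.} \cite{ATW}. What we need in addition is a joint bound on $N$ such changes of measure.

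\subsection{Preparation for the proof of Theorem \ref{thm:conc}}
Spin $i$ flips at rate $c_i=\frac12(1-\sigma_i\tanh(\beta h_i(\sigma)))\le1$. For $x\in\mathcal D^N$, let $U(t,x)$ be the expectation of $F$ along the path that equals $x$ on $[0,t]$ and then follows the Glauber dynamics. Let $\nabla_iU(t,x)$ be the increment of $U(t,x)$ when $x_i(t)$ is reversed and the path before $t$ is kept.

Conditioning on the first jump shows that, on an interval where $x$ is constant, $U(\cdot,x)$ is absolutely continuous with $\partial_tU=-\sum_ic_i\nabla_iU$. Hence, for a driven process with flip rates $\bar c_i$,
\begin{equation}\label{eq:mart}
U(t,\bar\sigma)-\int_0^t\sum_i\big(\bar c_i(u)-c_i(u,\bar\sigma(u))\big)\nabla_iU(u,\bar\sigma)\,du
\end{equation}
is a martingale. Its jumps are values of $\nabla_iU$, and its bracket is $\int\sum_i\bar c_i(\nabla_iU)^2du$. Note that $U(T,\cdot)=F$.

Now fix $t$ and a configuration $\sigma$. Consider the space of rings in $(t,T]$, each marked with its site and with the value drawn. Let $\mathbb Q$ be the law of these data when the dynamics starts from $\sigma$ at time $t$. Let $\mathbb Q_i$ be their law when it starts from $\sigma$ with spin $i$ reversed.

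\begin{prop}\label{prop:bessel}
The densities $Z_i=d\mathbb Q_i/d\mathbb Q$ exist. There is $\Lambda=\Lambda(L',\beta_*)$ such that, for every $v\in\R^N$,
$$\mathrm{Var}_{\mathbb Q}\Big(\sum_iv_iZ_i\Big)\le e^{\Lambda^2T}|v|^2.$$
Consequently $\sum_i\mathrm{Cov}_{\mathbb Q}(Z_i,\Phi)^2\le e^{\Lambda^2T}\,\mathrm{Var}_{\mathbb Q}(\Phi)$ for every $\Phi\in L^2(\mathbb Q)$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:conc}}
\noindent{\it Step 1:} Set
$$D(t)=\sup_{u\in[t,T]}\ \sup_{x\in\mathcal D^N}\sum_i\big(\nabla_iU(u,x)\big)^2,$$
which is finite because $F$ is bounded. Fix $t$ and $x$, and apply Proposition \ref{prop:bessel} with $\sigma=x(t)$. The marked rings extend $x$ to a path on $[0,T]$. Let $\Phi$ be the value of $F$ on this path. Let $\Phi_i$ be its value on the path built from the same marked rings after reversing $x_i(t)$. The two paths differ only in coordinate $i$, so $|\Phi_i-\Phi|\le\ell_i$. Since $\E_{\mathbb Q}Z_i=1$,
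$$\nabla_iU(t,x)=\E_{\mathbb Q}[Z_i\Phi_i]-\E_{\mathbb Q}[\Phi]=\E_{\mathbb Q}[Z_i(\Phi_i-\Phi)]+\mathrm{Cov}_{\mathbb Q}(Z_i,\Phi).$$
The first term on the right is at most $\ell_i$ in absolute value. By \eqref{eq:mart} with $\bar c=c$, we have $\mathrm{Var}_{\mathbb Q}(\Phi)\le\int_t^TD(u)du$. Proposition \ref{prop:bessel} therefore gives
$$D(t)\le2|\ell|^2+2e^{\Lambda^2T}\int_t^TD(u)\,du.$$
By Gr\"onwall's lemma, which replaces the subdivision of time in \cite{DMH},
\begin{equation}\label{eq:grad}
D(0)\le2|\ell|^2\exp\big(2Te^{\Lambda^2T}\big).
\end{equation}

\noindent{\it Step 2:} The martingale $U(t,\sigma)$ runs from $\E F(\sigma)$ to $F(\sigma)$. Its jumps are bounded by $D(0)^{1/2}$ and its bracket by $TD(0)$. Bernstein's inequality for martingales bounds the left side of \eqref{eq:bernstein} by
$$2\exp\Big(-\frac{r^2}{2(TD(0)+D(0)^{1/2}r/3)}\Big),$$
and \eqref{eq:bernstein} follows from \eqref{eq:grad}. For a driven process, $|\bar c_i-c_i|\le\frac12\beta_*|\bar h_i-h_i(\bar\sigma)|$. Taking expectations in \eqref{eq:mart} and using the Cauchy--Schwarz inequality in $i$ with \eqref{eq:grad} gives \eqref{eq:stab}. \qed

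\subsection{Proof of Proposition \ref{prop:bessel}}
The clocks have the same law under $\mathbb Q$ and $\mathbb Q_i$. Given the marked rings, the two configurations differ at site $i$ until the first ring $\rho_i$ of that site, and agree afterwards. Suppose that site $j$ rings at time $u$ and draws the value $\epsilon$. Let $\mathsf t_j=\tanh(\beta(u)h_j)$ be computed along the path started from $\sigma$. Under $\mathbb Q_i$, the argument of $\tanh$ is shifted by
$$\vartheta_{ji}=-2\beta(u)A_{ji}\sigma_i\mathbf 1_{\{u\le\rho_i\}}.$$
By the addition formula for $\tanh$, this ring multiplies the likelihood ratio by
$$\frac{1+\epsilon\tanh(\beta h_j+\vartheta_{ji})}{1+\epsilon\,\mathsf t_j}=1+(\epsilon-\mathsf t_j)B_{ji},\qquad B_{ji}=\frac{\tanh\vartheta_{ji}}{1+\mathsf t_j\tanh\vartheta_{ji}}.$$
The matrix $B=B(u)$ is predictable. Since $|\vartheta_{ji}|\le2\beta_*L'$ and $|\mathsf t_j|\le1$, Taylor's formula gives $|B_{ji}-\vartheta_{ji}|\le\Lambda'A_{ji}^2$, with $\Lambda'=\Lambda'(L',\beta_*)$. The matrix $(\vartheta_{ji})$ is $A$ times a diagonal matrix of norm at most $2\beta_*$. The row and column sums of $(A_{ji}^2)$ are at most $L'^2$. By Schur's test,
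$$\|B(u)\|\le\Lambda:=2\beta_*L'+\Lambda'L'^2.$$

Let $Z_i(u)$ be the product of these factors over the rings in $(t,u]$, so that $Z_i=Z_i(T)$. It is square integrable, being at most exponential in the number of rings. Under $\mathbb Q$, the variable $\epsilon-\mathsf t_j$ has conditional mean $0$ and conditional variance $1-\mathsf t_j^2\le1$. So $\sum_iv_iZ_i(u)$ is a martingale, with bracket
$$\int_t^u\sum_j(1-\mathsf t_j^2)\Big(\sum_iB_{ji}v_iZ_i\Big)^2du'\le\Lambda^2\int_t^u\sum_iv_i^2Z_i(u')^2du'.$$
Taking for $v$ a basis vector, Gr\"onwall's lemma gives $\E_{\mathbb Q}[Z_i(u)^2]\le e^{\Lambda^2(u-t)}$. Inserting this bound for general $v$ proves the first claim. The second follows from the Cauchy--Schwarz inequality with $v_i=\mathrm{Cov}_{\mathbb Q}(Z_i,\Phi)$. \qed

\section{Proof of the mean-field results}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:wp}}
\subsubsection*{Preliminaries}
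Define polynomials $P_p$ by
\begin{equation}\label{eq:P}
\frac{x-\mathcal R(z)}{1-z(x-\mathcal R(z))}=\sum_{p\ge0}P_p(x)z^p;
\end{equation}
compare Liu and Ma \cite{LM}. By \eqref{eq:Rtransform}, $\int P_p\,d\nu=0$ for every $p$. Put $\gamma_{pq}=\int P_pP_q\,d\nu$.

\begin{lem}\label{lem:algebra}
Let $R$ and $C$ be square matrices, with $R$ strictly lower triangular. Define $\Gamma$ by \eqref{eq:kernels}, and let $\Psi=C-R\Gamma R^\top$. Then
\begin{equation}\label{eq:GammaPsi}
\Gamma=\sum_{p,q\ge0}\gamma_{pq}\,R^p\,\Psi\,(R^\top)^q.
\end{equation}
In particular, $\Gamma$ is positive semidefinite if $\Psi$ is.
\end{lem}

\begin{proof}
Let $\mathsf g=\sum\gamma_{pq}z^pz'^q$ and $\mathsf k=\sum\kappa_{p+q+2}z^pz'^q=(\mathcal R(z)-\mathcal R(z'))/(z-z')$. With $\zeta(z)=\mathcal R(z)+1/z$, equation \eqref{eq:Rtransform} reads $\int(\zeta(z)-x)^{-1}\nu(dx)=z$. By \eqref{eq:P} and partial fractions,
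$$1+zz'\mathsf g=\frac1{zz'}\int\frac{\nu(dx)}{(\zeta(z)-x)(\zeta(z')-x)}=\frac{z-z'}{zz'(\zeta(z')-\zeta(z))}=\frac1{1-zz'\mathsf k}.$$
Hence $\mathsf k=\mathsf g\,(1-zz'\mathsf k)$. Let $z$ act as left multiplication by $R$ and $z'$ as right multiplication by $R^\top$. These operators commute and are nilpotent, and applying the identity to $C$ gives \eqref{eq:GammaPsi}. The right side of \eqref{eq:GammaPsi} equals $\int M(x)\Psi M(x)^\top\nu(dx)$ with $M(x)=\sum_pP_p(x)R^p$, which proves the last claim.
\end{proof}

For $\delta=T/n$, let $\fl t$ be the largest multiple of $\delta$ not exceeding $t$. For $\delta=0$, let $\fl t=t$. The \emph{$\delta$-effective spin} is defined with $s(\fl u)$ in place of $s(u)$ in \eqref{eq:efffield}. A \emph{$\delta$-solution} satisfies Definition \ref{def:sol} for this spin, with $\fl t,\fl u$ in place of $t,u$ on the right sides of \eqref{eq:DMFT}.

Given the past, a redrawn spin lies at mean distance at most $1$ from its conditional mean. Thus $\E|Y_t(f)|\le\beta_*\int_0^t|f|$. So the last right side in \eqref{eq:DMFT} is always given by a kernel bounded by $\beta_*$, and every $\delta$-solution satisfies
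\begin{equation}\label{eq:apriori}
|m|\le1,\qquad|C|\le1,\qquad|R|\le\beta_*.
\end{equation}
For two triples, set
$$d(t)=\sup_{u,u'\le t}\Big(|m-m'|(u)+|C-C'|(u,u')+\int_0^u|R-R'|(u,v)\,dv\Big).$$

\begin{lem}\label{lem:lip}
Consider two triples that satisfy \eqref{eq:apriori} and have positive semidefinite $\Gamma$ and $\Gamma'$. Let $\E$ and $\E'$ refer to the associated $\delta$- and $\delta'$-effective spins. If $|f|\le1$, and $\phi$ is a function of the spin path on $[0,t]$ with $|\phi|\le1$, then
$$\big|\E[\phi]-\E'[\phi]\big|+\big|\E[\phi Y_t(f)]-\E'[\phi Y_t(f)]\big|\lesssim\int_0^td(u)\,du+\delta+\delta'.$$
\end{lem}

\begin{proof}
As operators on bounded functions on $[0,t]$, $R^p$ has norm at most $(\beta_*T)^p/p!$, and $R^p-R'^p$ has norm at most $d(t)(2\beta_*T)^{p-1}/(p-1)!$. Therefore
\begin{equation}\label{eq:kerlip}
\sup_{u,u'\le t}\Big(|\Gamma-\Gamma'|(u,u')+\int_0^u|K-K'|(u,v)\,dv\Big)\lesssim d(t).
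\end{equation}

Condition on $s(0)$ and on the rings $\tau_1<\dots<\tau_r$ in $[0,t]$. For $\mathbf s\in\{-1,1\}^r$ and $\mathbf h\in\R^r$, put
$$\Pi_{\mathbf s}(\mathbf h)=\prod_{k=1}^r\tfrac12\big(1+\mathbf s_k\tanh(\beta(\tau_k)\mathbf h_k)\big).$$
The two conditional expectations under $\E$ are $\sum_{\mathbf s}\phi(\mathbf s)\,\E[\Theta_{\mathbf s}(\mathbf g+\mu_{\mathbf s})]$, with $\Theta_{\mathbf s}=\Pi_{\mathbf s}$ and $\Theta_{\mathbf s}=\sum_kf(\tau_k)\partial_k\Pi_{\mathbf s}$ respectively. Here $\mathbf g=(g(\tau_k))_k$, and $\mu_{\mathbf s,k}$ is the rest of the field \eqref{eq:efffield} at $\tau_k$. It depends on $\mathbf s$ only through $\mathbf s_1,\dots,\mathbf s_{k-1}$. Since the path has at most $r$ jumps, \eqref{eq:kerlip} gives
$$|\mu_{\mathbf s,k}-\mu'_{\mathbf s,k}|\lesssim d(\tau_k)+r(\delta+\delta'),\qquad|\Gamma-\Gamma'|(\tau_k,\tau_l)\lesssim d(\tau_k)+d(\tau_l).$$

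Interpolate the means and the covariances linearly. The derivative of $\E[\Theta_{\mathbf s}]$ along the interpolation is
$$\sum_k(\mu'-\mu)_{\mathbf s,k}\,\E[\partial_k\Theta_{\mathbf s}]+\frac12\sum_{k,l}(\Gamma'-\Gamma)(\tau_k,\tau_l)\,\E[\partial_k\partial_l\Theta_{\mathbf s}].$$
Each partial derivative of $\Pi_{\mathbf s}$ of order at most three is $\lesssim\Pi_{\mathbf s}$ in absolute value. The interpolated mean at $\tau_k$ still depends only on earlier spins, so the values of $\Pi_{\mathbf s}$ sum to $1$ over $\mathbf s$. The conditional difference is thus
$$\lesssim(1+r)^2\sum_{k\le r}\big(d(\tau_k)+r(\delta+\delta')\big).$$
Averaging over the Poisson clock proves the lemma.
\end{proof}

\subsubsection*{Completion of the proof}
\noindent{\it Step 1: existence for $\delta=T/n$.} We look for $m$, $C$ and the rows of $R$ constant on the cells $[k\delta,(k+1)\delta)$. Write $m_k$, $C_{kl}$, $s^k$, $g^k$ for the values at the grid points, and $R_{kl}=\int_{l\delta}^{(l+1)\delta}R(k\delta,u)du$. The matrix $(R_{kl})$ is strictly lower triangular. On step functions, \eqref{eq:kernels} reduces to the same formulas for matrices, and the field in cell $k$ is
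\begin{equation}\label{eq:discfield}
g^k+\sum_{l<k}K_{kl}s^l+a\,m_k+b.
\end{equation}

We start from $C_{00}=1$ and $\Gamma_{00}=\kappa_2\ge0$. Suppose that the solution is built on the indices up to $k$, with $\Gamma$ positive semidefinite there. This determines $s$ up to time $(k+1)\delta$, and the equations define $m$, $C$ and $R$ at index $k+1$. The formula for $\Pi_{\mathbf s}$ shows that $R_{jl}$ is the mean of $\partial_{g^l}\E[s^j|g]$. Gaussian integration by parts then gives
\begin{equation}\label{eq:ibp}
\E[s^jg^l]=(R\Gamma)_{jl}.
\end{equation}
On the indices up to $k+1$, the vector $s-Rg$ involves only $g^0,\dots,g^k$. By \eqref{eq:ibp}, its matrix of second moments is $\Psi=C-R\Gamma R^\top$. So $\Psi$ is positive semidefinite, and by Lemma \ref{lem:algebra} so is $\Gamma$. This completes the induction.

\smallskip
\noindent{\it Step 2: the limit $\delta\to0$.} Replacing $\fl t,\fl u$ by $t,u$ in the equations costs $O(\delta)$, because it matters only if the clock rings in between. For a $\delta$-solution and a $\delta'$-solution, Lemma \ref{lem:lip} thus gives $d(t)\lesssim\int_0^td+\delta+\delta'$, whence
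\begin{equation}\label{eq:cauchy}
d(T)\lesssim\delta+\delta'.
\end{equation}
The case $\delta=\delta'=0$ is uniqueness. The solutions of Step 1 form a Cauchy sequence. Their limit satisfies \eqref{eq:apriori}, has a positive semidefinite $\Gamma$ by \eqref{eq:kerlip}, and solves \eqref{eq:DMFT} by Lemma \ref{lem:lip}. \qed

\subsection{The dynamics with frozen fields}
In this subsection $\delta=T/n$ is fixed, and $m,C,R,K,\Gamma,\Psi$ are the vectors and matrices of Step 1 above. Let $s^\delta$ be the corresponding effective spin. In the spirit of \cite{DGPZ}, let $\bar\sigma$ be the driven process with $\bar\sigma(0)=\sigma(0)$ and
$$\bar h(t)=J\bar\sigma^k+(a\,m_k+b)\xi\quad\text{for }k\delta<t\le(k+1)\delta,\qquad\bar\sigma^k=\bar\sigma(k\delta).$$

We encode all the randomness of site $i$ in one standard Gaussian variable $w_i$. Its sign is $\xi_i$. Its modulus measurably encodes $\varepsilon_i$, the clock, and a sequence of independent uniform variables. At a ring, we set $\bar\sigma_i=\xi_i$ if the next uniform variable is below $\frac12(1+\tanh(\beta\xi_i\bar h_i))$, and $\bar\sigma_i=-\xi_i$ otherwise.

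Define vectors of $\R^N$ by
$$g^k=J\bar\sigma^k-\sum_{l<k}K_{kl}\bar\sigma^l,\qquad\psi^k=\bar\sigma^k-\sum_{l<k}R_{kl}\,g^l.$$
This is the change of variables of orthogonal message passing \cite{MP,DSL}. The matrix $J$ acts on sites, while $R$ and $K=\mathcal R(R)$ act on times, so all three commute. We have $g=(J-K)\bar\sigma$ and $\psi=(1-R(J-K))\bar\sigma$. By \eqref{eq:P},
\begin{equation}\label{eq:gpsi}
g=\sum_{p}P_p(J)R^p\psi.
\end{equation}

In cell $k$, the field at site $i$ is $g_i^k+\sum_{l<k}K_{kl}\bar\sigma_i^l+(am_k+b)\xi_i$. Hence the path of site $i$ is $\bar\sigma_i=S(w_i,g_i)$, for a measurable map $S$ that does not depend on $N$. Its value $S_k$ at time $k\delta$ involves only $w_i$ and $g_i^0,\dots,g_i^{k-1}$.

Let $W\sim\mathcal N(0,1)$ and $G\sim\mathcal N(0,\Gamma)$ be independent. By \eqref{eq:discfield} and the symmetry of $G$, the pair $(\mathrm{sign}\,W,S(W,G))$ has the law of $(\xi_0,\xi_0s^\delta)$. Almost surely no uniform variable equals its threshold, so $S(W,\cdot)$ is constant near $G$.

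Finally, $\psi_i^k=\phi_k(w_i,g_i)$ with $\phi_k(w,g)=S_k(w,g)-\sum_{l<k}R_{kl}g^l$. This function is odd in $(w,g)$. Together with \eqref{eq:ibp}, this gives
\begin{equation}\label{eq:orth}
\E[\phi_k]=0,\qquad\E[\phi_kG^l]=0,\qquad\E[\phi_k\phi_l]=\Psi_{kl},
\end{equation}
where $\phi_k=\phi_k(W,G)$. Let $(I,I')$ be a uniform pair of distinct sites, independent of everything else.

\begin{prop}\label{prop:SE}
Under Assumption \ref{ass}, the vector $(w_I,g_I,w_{I'},g_{I'})$ converges in law to two independent copies of $(W,G)$, and $|g_I|^2$ is uniformly integrable.
\end{prop}

We will use the following property of stable convergence, see Jacod and M\'emin \cite{JM}.

\begin{itemize}
\item[(S)] Suppose that $(w^N,g^N)\to(W,G)$ in law and that the law of $w^N$ does not depend on $N$. Then $\E f(w^N,g^N)\to\E f(W,G)$ for every bounded Borel $f$ such that $f(W,\cdot)$ is almost surely continuous at $G$.
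\end{itemize}

For a random vector $X\in\R^N$, put $\|X\|_N^2=N^{-1}\E|X|^2$. Let $\diamond$ be the Wick product of polynomials in $w=(w_1,\dots,w_N)$, recalled in Appendix \ref{app:chaos}, and apply it to vectors coordinatewise.

A \emph{polynomial scheme} of length $k$ is a family $(\hat\psi^l,\hat g^l)_{l<k}$ with two properties. First, $\hat g=\sum_pP_p(J)R^p\hat\psi$. Second, $\hat\psi^l$ is a linear combination of $w$ and of Wick products of two or more factors taken from $w,\hat g^0,\dots,\hat g^{l-1}$. Repeated factors are allowed, and the coefficients do not depend on $N$.

\begin{lem}\label{lem:scheme}
Under Assumption \ref{ass}, every polynomial scheme has the following properties.
\begin{itemize}
\item[(i)] The limits $\hat\Psi_{ll'}=\lim N^{-1}\E\langle\hat\psi^l,\hat\psi^{l'}\rangle$ exist. Let $\hat\Gamma=\sum_{p,q}\gamma_{pq}R^p\hat\Psi(R^\top)^q$. All moments of $(w_I,\hat g_I,w_{I'},\hat g_{I'})$ converge to those of two independent vectors with law $\mathcal N(0,1)\otimes\mathcal N(0,\hat\Gamma)$.
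\item[(ii)] If $\chi$ is a Wick product of factors taken from $w$ and the $\hat g^l$, and $\pi$ is the corresponding Wick monomial for this Gaussian law, then $\|\chi-\pi(w,\hat g)\|_N\to0$.
\end{itemize}
\end{lem}

This is a version of the state evolution of \cite{DLS,DSL} that needs no rate on the entries. It is proved in Appendix \ref{app:chaos}.

\begin{proof}[Proof of Proposition \ref{prop:SE}]
We prove two statements by induction on $k$. Both are trivial for $k=0$.
\begin{itemize}
\item[(a)] For every $\eta>0$, some scheme of length $k$ has $\limsup_N\|\psi^l-\hat\psi^l\|_N\le\eta$ for all $l<k$.
\item[(b)] The proposition holds for $(g^l)_{l<k}$.
\end{itemize}
Assume them for $k$. By \eqref{eq:gpsi}, the schemes in (a) satisfy $\limsup_N\|g^l-\hat g^l\|_N=O(\eta)$. By (b), their matrices $\hat\Gamma$ tend to $(\Gamma_{ll'})_{l,l'<k}$ as $\eta\to0$.

Fix $\eta'>0$. By \eqref{eq:orth}, the chaos expansion of $\phi_k$ has no constant term, and its linear term is a multiple of $W$. So $\phi_k$ is within $\eta'$, in $L^2(W,G)$, of a finite combination $\pi$ of $W$ and of Wick monomials of degree at least two in $W,G^0,\dots,G^{k-1}$. Approximating $S_k$ by a bounded Lipschitz function, we also find a Lipschitz $\tilde\phi$ within $\eta'$ of $\phi_k$, with $\tilde\phi-\phi_k$ bounded.

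Take a scheme from (a). Extend it by defining $\hat\psi^k$ as the combination of $w$ and Wick products that has the coefficients of $\pi$. Let $\hat\pi$ be the same combination of Wick monomials for the covariance $\hat\Gamma$. Then
\begin{align*}
\|\psi^k-\hat\psi^k\|_N\le{}&\|(\phi_k-\tilde\phi)(w,g)\|_N+\|\tilde\phi(w,g)-\tilde\phi(w,\hat g)\|_N\\
&+\|(\tilde\phi-\hat\pi)(w,\hat g)\|_N+\|\hat\pi(w,\hat g)-\hat\psi^k\|_N.
\end{align*}
Let $N\to\infty$. The first term is eventually at most $\eta'+o(1)$, by (b) and (S). The second is $O(\eta)$. By Lemma \ref{lem:scheme} (i), the third tends to a Gaussian $L^2$ norm, which converges to $\|\tilde\phi-\pi\|_{L^2(W,G)}\le2\eta'$ as $\eta\to0$. The fourth vanishes by Lemma \ref{lem:scheme} (ii). For small $\eta$ the total is at most $4\eta'$, which proves (a) for $k+1$.

By (b), (S) and \eqref{eq:orth}, we have $N^{-1}\E\langle\psi^l,\psi^{l'}\rangle\to\Psi_{ll'}$ for $l,l'\le k$. As the extended schemes become more accurate, $\hat\Psi$ therefore tends to $\Psi$, and $\hat\Gamma$ tends to $\Gamma$ by \eqref{eq:GammaPsi}. So $(g^l)_{l\le k}$ is approximated in $\|\cdot\|_N$, to any accuracy, by vectors to which Lemma \ref{lem:scheme} (i) applies with $\hat\Gamma$ arbitrarily close to $\Gamma$. This proves (b) for $k+1$.
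\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\noindent{\it Step 1: the frozen dynamics.} Fix $\delta=T/n$ and assume $|\varphi|\le1$. Proposition \ref{prop:SE} and (S), applied to one site and to two sites, give
\begin{equation}\label{eq:LLN}
\frac1N\sum_i\varphi(\xi_i,\bar\sigma_i)\longrightarrow\E\big[\varphi(\xi_0,\xi_0s^\delta)\big]\quad\text{in }L^2.
\end{equation}
In particular $N^{-1}\langle\xi,\bar\sigma^k\rangle\to m_k$. In the same way, by uniform integrability and \eqref{eq:ibp},
\begin{equation}\label{eq:LLNenergy}
e_N(\bar\sigma^k)=\frac1{2N}\sum_i\bar\sigma_i^k\Big(g_i^k+\sum_{l<k}K_{kl}\bar\sigma_i^l\Big)\longrightarrow\frac12(R\Gamma+KC)_{kk}\quad\text{in }L^1,
\end{equation}
where the matrices are those of the $\delta$-solution.

\smallskip
\noindent{\it Step 2: comparison.} Given $(\xi,\sigma(0))$, the field \eqref{eq:field} has the form of Section \ref{sec:tool}, with $A=J+\frac aN(\xi\xi^\top-\mathrm{Id})$, $\theta=b\xi$ and $L'=L+|a|$. For $k\delta<t\le(k+1)\delta$,
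$$\bar h(t)-h(\bar\sigma(t))=A\big(\bar\sigma^k-\bar\sigma(t)\big)+a\big(m_k-N^{-1}\langle\xi,\bar\sigma^k\rangle\big)\xi+\frac aN\bar\sigma^k.$$
Counting rings gives $\E|\bar\sigma^k-\bar\sigma(t)|^2\le4N\delta$. By Step 1, the other two terms are $o(\sqrt N)$ in mean. We apply \eqref{eq:stab} conditionally and then average. For all $F$, possibly depending on $\xi$, that satisfy \eqref{eq:lip} with $\ell_i=2/N$, we obtain
\begin{equation}\label{eq:compare}
|\E F(\sigma)-\E F(\bar\sigma)|\lesssim\sqrt\delta+o(1),
\end{equation}
where $o(1)$ is uniform in $F$ and tends to $0$ as $N\to\infty$ for fixed $\delta$.

\smallskip
\noindent{\it Step 3: conclusion.} Take $F(x)=\big|N^{-1}\sum_i\varphi(\xi_i,x_i)-\E\varphi(\xi_0,\xi_0s)\big|$. By Lemma \ref{lem:lip} and \eqref{eq:cauchy}, the laws of $s^\delta$ and $s$ are within $O(\delta)$ in total variation. Then \eqref{eq:LLN} and \eqref{eq:compare} give $\limsup_N\E F(\sigma)\lesssim\sqrt\delta$. Letting $\delta\to0$ proves the first claim.

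For the energy, apply \eqref{eq:compare} to functions of the configuration at time $t$. By Kantorovich duality on $\{-1,1\}^N$, we can couple $\sigma(t)$ and $\bar\sigma(t)$ so that the mean fraction of sites where they differ is $\lesssim\sqrt\delta+o(1)$. Moreover,
\begin{equation}\label{eq:holder}
|e_N(\sigma)-e_N(\sigma')|\le LN^{-1/2}|\sigma-\sigma'|,
\end{equation}
which also allows us to replace $\bar\sigma(t)$ by $\bar\sigma(\fl t)$. For $k\delta=\fl t$, the limit in \eqref{eq:LLNenergy} is within $O(\delta)$ of $e(t)$, by \eqref{eq:kerlip} and \eqref{eq:cauchy}. Hence $\limsup_N\E|e_N(\sigma(t))-e(t)|\lesssim\delta^{1/4}$, and we let $\delta\to0$. \qed

\subsection{Proof of Theorem \ref{thm:free}}
Take $a=b=0$ and a constant inverse temperature $\beta'\le\beta$. Let $\pi$ be the Gibbs measure and $\mathcal E$ the Dirichlet form of the dynamics. We use a theorem of Anari {\it et al.} \cite{AJKPV}: if $\beta'(\lambda_{\max}-\lambda_{\min})\le1-\epsilon$, then $\varrho\,\mathrm{Ent}_\pi(f)\le\mathcal E(f,\log f)$ for all $f>0$, where $\varrho>0$ depends only on $\epsilon$. The relative entropy of the uniform law with respect to $\pi$ is at most $\beta LN$. That of the law of $\sigma(t)$ is therefore at most $\beta LNe^{-\varrho t}$.

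If $f$ is $1$-Lipschitz for the Hamming distance, then $\mathcal E(e^{\lambda f},\lambda f)\le\frac12\lambda^2N\pi(e^{\lambda f})$. Herbst's argument gives $\log\pi(e^{\lambda(f-\pi(f))})\le\lambda^2N/(2\varrho)$. By the duality of Bobkov and G\"otze \cite{BG}, $\sigma(t)$ can be coupled with a sample of $\pi$ at mean Hamming distance at most $N(2\beta Le^{-\varrho t}/\varrho)^{1/2}$. By \eqref{eq:holder} and Theorem \ref{thm:main},
$$\limsup_N|\pi(e_N)-e(t)|\le c\,e^{-\varrho t/4},$$
with $c$ independent of $t$. So $\pi(e_N)$ converges to $\lim_{t\to\infty}e(t)$, which depends only on $\nu$ and $\beta'$. The quantity $\pi(e_N)$ is bounded, and it is the derivative of the free energy in $\beta'$. Integrating over $\beta'\in[0,\beta]$ proves the first claim. For the three models, $\lambda_{\max}-\lambda_{\min}\to2$. \qed

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:scheme}}\label{app:chaos}
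For $u\in(\R^N)^{\otimes q}$, let $\mathcal I(u)=\sum u_{k_1\dots k_q}:\!w_{k_1}\cdots w_{k_q}\!:$ be the associated element of the $q$-th Wiener chaos. It satisfies $\E[\mathcal I(u)^2]\le q!\,|u|^2$. The Wick product is the bilinear operation with $\mathcal I(u)\diamond\mathcal I(v)=\mathcal I(u\otimes v)$.

We call the $q$ indices of $u$ its \emph{slots}. The product formula \cite[Chapter 3]{Jan} states that $\prod_a\mathcal I(u^a)$ is the sum of $\mathcal I(u_\mathfrak m)$ over all partial matchings $\mathfrak m$ of slots belonging to different factors. Here $u_\mathfrak m$ is $\bigotimes_au^a$ contracted along $\mathfrak m$. As in the fourth moment theorem of Nualart and Peccati \cite{NP}, Gaussian behaviour will follow from the smallness of contractions.

\smallskip
\noindent{\it Step 1: bounded and flat arrays.} An \emph{array} of order $q\ge1$ is a family $u=(u_i)_{i\le N}$ of tensors of order $q$, given for each $N$. For a set $\mathcal A$ of slots, let $u_{i,\mathcal A}$ be $u_i$ viewed as a matrix, with columns indexed by the slots in $\mathcal A$ and rows by the others.
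\begin{itemize}
\item The array is \emph{bounded} if $\|\sum_iu_{i,\mathcal A}^\top u_{i,\mathcal A}\|=O(1)$ for every nonempty $\mathcal A$.
\item It is \emph{flat} if it is bounded and $\max_i\|u_{i,\mathcal A}\|\to0$ for every nonempty proper $\mathcal A$.
\end{itemize}
Bounded arrays of order one are flat. This applies to the canonical basis, which represents $w$. Taking for $\mathcal A$ the set of all slots, a bounded array satisfies $|\sum_ic_iu_i|=O(|c|)$. Thus the vector $(\mathcal I(u_i))_i$ has a covariance matrix of bounded norm.

Write $(Bu)_i=\sum_jB_{ij}u_j$ and $(u*v)_i=u_i\otimes v_i$. Let $u$ and $v$ be bounded, and let $\|B\|=O(1)$. We claim that
\begin{equation}\label{eq:closure}
Bu\text{ and }u*v\text{ are bounded, and }B(u*v)\text{ is flat if }|B|_\infty\to0.
\end{equation}
For $Bu$, the matrix in the definition is at most $\|B\|^2$ times that of $u$. For $u*v$, we may assume that $\mathcal A$ contains a slot of $u$. Dropping $\mathcal A$ from the notation,
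$$\sum_iu_i^\top u_i\otimes v_i^\top v_i\le\max_i|v_i|^2\sum_iu_i^\top u_i\otimes\mathrm{Id}.$$
For the last claim, let $\mathcal A$ be nonempty and proper. Exchanging $u$ and $v$ if needed, $u$ has a row slot and $v$ has a column slot. Writing $u_j\otimes v_j=(u_j\otimes\mathrm{Id})(\mathrm{Id}\otimes v_j)$, we get
$$\Big\|\sum_jB_{ij}\,u_j\otimes v_j\Big\|\le|B|_\infty\Big\|\sum_ju_ju_j^\top\Big\|^{1/2}\Big\|\sum_jv_j^\top v_j\Big\|^{1/2}=O(|B|_\infty).$$
This proves \eqref{eq:closure}.

\smallskip
\noindent{\it Step 2: Wick's formula.} A \emph{flat vector} is a finite sum of vectors $(\mathcal I(u_i))_i$ with $u$ flat. For flat vectors $X^1,\dots,X^r$, we claim that, in $L^2$ and uniformly in the sites $i_1,\dots,i_r$,
\begin{equation}\label{eq:wick}
\prod_{a=1}^rX^a_{i_a}=\sum_{\mathfrak p}\ \prod_{\{a,a'\}\in\mathfrak p}\E\big[X^a_{i_a}X^{a'}_{i_{a'}}\big]\ \mathop{\Diamond}_{a\text{ unpaired}}X^a_{i_a}+o(1).
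\end{equation}
The sum runs over the partial pairings $\mathfrak p$ of $\{1,\dots,r\}$.

By multilinearity, assume that each $X^a$ comes from a single array $u^a$. In the product formula, consider the matchings in which every factor is either untouched, or entirely matched with the whole of one other factor. They add up to the sum in \eqref{eq:wick}. In any other matching there are two factors $a,a'$ such that the slots of $a$ matched to $a'$ form a nonempty proper set $\mathcal A$. Contracting these two first gives a tensor of norm at most $\|u^a_{i_a,\mathcal A}\|\,|u^{a'}_{i_{a'}}|=o(1)$. Then contract the remaining factors one at a time, along all shared slots. By the Cauchy--Schwarz inequality, each step multiplies the norm by $O(1)$. This proves \eqref{eq:wick}.

Taking expectations, the joint moments of flat vectors obey the Gaussian moment formula up to a uniform $o(1)$.

Say that a finite family $X=(X^a)_a$ of flat vectors \emph{has covariance $\Sigma$} if there are sets $\mathcal G_N$ of $N-o(N)$ sites such that
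$$\max_{i,j\in\mathcal G_N}\big|\E[X_i^aX_j^{a'}]-\delta_{ij}\Sigma_{aa'}\big|\longrightarrow0\quad\text{for all }a,a'.$$
In that case, the moments of $(X_i,X_j)$ tend to those of $\mathcal N(0,\Sigma)^{\otimes2}$, uniformly over distinct $i,j\in\mathcal G_N$. Monomials and Wick monomials of $\mathcal N(0,\Sigma)$ are related by the exact form of \eqref{eq:wick}. By induction on the degree, a Wick product of the $X_i^a$ therefore equals the corresponding Wick monomial of $X_i$ up to $o(1)$ in $L^2$, uniformly on $\mathcal G_N$. All these variables have uniformly bounded moments, so the other $o(N)$ sites do not affect averages.

It remains to show that $(w,\hat g)$ is a family of flat vectors with covariance $1\oplus\hat\Gamma$.

\smallskip
\noindent{\it Step 3: nonlinear terms are uncorrelated across sites.} Let $X$ be a family of flat vectors with covariance $\Sigma$. Let $\chi$ and $\chi'$ be Wick products, each of at least two members of $X$. Let $\pi$ and $\pi'$ be the corresponding Wick monomials, and put $\lambda=\E[\pi(Z)\pi'(Z)]$ with $Z\sim\mathcal N(0,\Sigma)$. We claim that
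\begin{equation}\label{eq:white}
\big|\E[\chi\chi'^\top]-\lambda\,\mathrm{Id}\big|^2=o(N).
\end{equation}

By Step 1, this matrix has bounded operator norm. So its rows and columns outside $\mathcal G_N$ contribute $o(N)$. Let $E$ be the matrix obtained by setting them to zero. By Step 2, $|E|_\infty\to0$. By \eqref{eq:closure}, $V=E\chi'$ is then a flat vector. The Gaussian moment formula for the family $(X,V)$ gives, uniformly in $i\in\mathcal G_N$,
$$\E[\chi_iV_i]=\E[\pi(X_i)V_i]+o(1)=\sum_a\E[X_i^aV_i]\,\E[\partial_a\pi(Z)]+o(1)=o(1).$$
The last equality holds because $\pi$ is a Wick monomial of degree at least two. On the other hand,
$$\E[\chi_iV_i]=\sum_jE_{ij}\E[\chi_i\chi_j']=\sum_jE_{ij}^2+\lambda E_{ii}.$$
Summing over $i\in\mathcal G_N$ proves \eqref{eq:white}.

\smallskip
\noindent{\it Step 4: induction.} The family $\{w\}$ has covariance $1$. Suppose that $(w,\hat g^0,\dots,\hat g^{k-1})$ is flat and has a covariance. Wick products of two or more factors lie in chaoses of order at least two, so they are orthogonal to every $w_j$. With \eqref{eq:white}, this gives numbers $c_l$ and $\hat\Psi_{ll'}$ such that, for $l,l'\le k$,
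$$\E[\hat\psi^lw^\top]=c_l\,\mathrm{Id},\qquad\big|\E[\hat\psi^l(\hat\psi^{l'})^\top]-\hat\Psi_{ll'}\mathrm{Id}\big|^2=o(N).$$
Taking traces identifies $\hat\Psi$ with the limit in the statement.

Since $\int P_p\,d\nu=0$, Assumption \ref{ass} gives $|P_p(J)|_\infty\to0$. Hence $\hat g^k$ is flat by \eqref{eq:closure}, and $|\E[\hat g^lw^\top]|_\infty\to0$ for $l\le k$. Moreover,
$$\E\big[\hat g^l(\hat g^{l'})^\top\big]=\sum_{p,q}\big(R^p\hat\Psi(R^\top)^q\big)_{ll'}\,(P_pP_q)(J)+E^{ll'},\qquad|E^{ll'}|^2=o(N).$$
By Assumption \ref{ass}, the sum is entrywise $\hat\Gamma_{ll'}\mathrm{Id}+o(1)$. If $\epsilon_N\to0$ slowly enough, only $o(N)$ rows of the matrices $E^{ll'}$ contain an entry larger than $\epsilon_N$ in absolute value. Removing these sites shows that $(w,\hat g^0,\dots,\hat g^k)$ has covariance $1\oplus\hat\Gamma$. \qed

\subsection{Proof of Proposition \ref{prop:examples}}\label{app:examples}
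Suppose that $J$ satisfies Assumption \ref{ass} for a centred $\nu$, except that its diagonal is not zero. The diagonal then tends to $0$ uniformly. Erasing it changes each $J^p$ by $o(1)$ in operator norm, so we may ignore this operation.

(i) Each power of $J$ is either $J$ or $\mathrm{Id}$, which gives the claim. The matrix \eqref{eq:sine}, with its diagonal restored, is the orthogonal matrix of the discrete sine transform. On the hypercube, the two paths of length two between opposite corners of a square have opposite signs, so $J^2=\mathrm{Id}$.

(ii) The entry $(O\Lambda^pO^\top)_{ij}$ has mean $\delta_{ij}N^{-1}\mathrm{Tr}\,\Lambda^p$. It is a $2\|\Lambda\|^p$-Lipschitz function of $O$ for the Hilbert--Schmidt norm. Changing the sign of a column of $O$ does not affect it, so we may take $O$ uniform on $SO(N)$. By concentration of measure on this group, a deviation $r$ has probability at most $2e^{-cNr^2}$, with $c>0$ independent of $N$. A union bound and the Borel--Cantelli lemma conclude.

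(iii) The matrix $H=N^{-1}\sum_{\mu\ge2}\xi^\mu(\xi^\mu)^\top$ has constant diagonal $(P-1)/N$, and its norm is almost surely bounded in $N$. Let $\mathsf m$ be the Stieltjes transform of the Marchenko--Pastur law whose free cumulants all equal $\alpha$. The local law of Bloemendal {\it et al.} \cite{BEKYY} implies that, for each fixed $z\notin\R$, almost surely
$$\big|(H-z)^{-1}-\mathsf m(z)\mathrm{Id}\big|_\infty\to0.$$
Cauchy's formula on a large circle and dominated convergence give the corresponding statement for each power of $H$. Subtracting the diagonal centres the limit law and leaves $\kappa_p=\alpha$ for $p\ge2$. \qed

\end{document}
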